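\documentclass[journal,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\gf}{\mathrm{GF}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\BSC}{\mathrm{BSC}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator*{\avg}{avg}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}

\begin{document}

\title{BCH Codes Achieve Capacity Under Block Decoding at Rates up to $0.83$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Primitive BCH codes are known to achieve capacity on the erasure channel. We study their block error probability on other symmetric channels. Let $n=2^m-1$ with $m$ prime. We prove that binary BCH codes of length $n$ and limiting rate $R\le 0.83$ have block error probability $\exp(-\Omega(n/\log n))$ on every binary memoryless symmetric channel of capacity greater than $R$. The main step holds for all doubly transitive codes and all rates. On the binary symmetric channel, a vanishing bit error probability drops to $\exp(-\sqrt{\ln n})$ after an arbitrarily small improvement of the channel.
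\end{abstract}

\section{Introduction}

We write a binary linear code $\C$ of length $N$ multiplicatively, as a subgroup of $\{\pm1\}^N$. Its rate is $N^{-1}\log_2|\C|$. It is \emph{doubly transitive} if its permutation automorphism group is. The binary symmetric channel $\BSC_\theta$ multiplies each symbol by an independent sign of mean $\theta$, so its crossover probability is $(1-\theta)/2$. A \emph{binary memoryless symmetric} (BMS) channel is equivalent to $\BSC_\Theta$, where $\Theta\in[0,1]$ is drawn afresh for each symbol and is known to the receiver. Error probabilities refer to optimal decoding of a uniformly chosen codeword. A family of codes \emph{achieves capacity} if its error probability tends to zero whenever its limiting rate is below capacity. The statement for block errors is stronger than the statement for bit errors.

Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke proved that doubly transitive codes achieve capacity on the erasure channel for bit errors, and that Reed--Muller and BCH codes do so for block errors \cite{KKM}. H\k{a}z{\l}a, Samorodnitsky and Sberlo transferred erasure results to the BSC, at rates bounded away from capacity \cite{HSS}; see also \cite{KH}. Reeves and Pfister reached capacity on BMS channels for bit errors of Reed--Muller codes, and asked for an extension to other codes \cite{RP}. Abbe and Sandon settled block errors for Reed--Muller codes \cite{AS}. These proofs, and their extensions in \cite{PR}, use the fact that the code can be punctured to shorter codes of almost the same rate. No such property is known for BCH codes. General passages from bit errors to block errors are available on the erasure channel \cite{PSZ}, or after changing the code by concatenation \cite{Zhang}.

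In this paper we show that BCH codes themselves achieve capacity for block errors on every BMS channel (Theorem~\ref{thm-main}). There are two restrictions. The rate must be at most $0.83$, and the least prime factor of $m$ must tend to infinity. Neither restriction is needed for the passage from bit errors to block errors (Theorem~\ref{thm-boost} and Corollary~\ref{cor-block}).

Li, Li, Ding and Liu determined dimensions of LCD BCH codes by reading cyclotomic cosets from digit expansions \cite{LLDL}. Cyclotomic cosets also appear here, in a simple form, for a different purpose. The absence of short cosets excludes small representations of the stabilizer of a coordinate, and this constrains the Fourier expansion of the optimal decoder. Several ingredients are borrowed. Revealing random symbols follows Montanari \cite{Mon}, and identity \eqref{eq-nish} is due to Nishimori \cite{Nish}. Splitting polynomials into nearly Gaussian factors is in the spirit of \cite{Kane,DS}. Schramm and Steif showed that a function which reads few coordinates has little low-degree weight \cite{SS}, and Section~\ref{sec-boost} uses a related principle.

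\section{Cyclotomic cosets, BCH codes and posterior means}

This section fixes notation and records the standard facts used later. Entropies are in nats.

\subsection{Cyclotomic cosets and BCH codes}

Let $n=2^m-1$. The cyclotomic coset of $i$ is $C_i=\{2^ji \bmod n: j\ge0\}$. Let $G$ be the permutation group of $\gf(2^m)$ generated by the affine maps $x\mapsto ax+b$ with $a\neq0$ and by $x\mapsto x^2$. Let $G_0$ be the stabilizer of $0$.

\begin{lemma}\label{lem-coset}
In a complex representation of $G_0$ whose dimension is less than the least prime factor of $m$, every map $x\mapsto ax$ acts trivially.
\end{lemma}
\begin{proof}
The representation splits into characters of $\gf(2^m)^*$, indexed by residues $i$ modulo $n$. Squaring permutes the characters that occur, so their indices form a union of cosets. Doubling rotates the $m$-digit binary expansion of $i$, so $|C_i|$ is the period of this word and divides $m$. The period is $1$ only for $i\equiv0$. Hence no other coset fits.
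\end{proof}

The narrow-sense primitive BCH code $\C_{(2,n,\delta,1)}$ is the cyclic code with defining set $C_1\cup\dots\cup C_{\delta-1}$. If its rate is $R$, then $(1-R)n\le m(\delta-1)$, and the BCH bound gives
\begin{equation}\label{eq-bch}
d\ge (1-R)n/m .
\end{equation}
Its extension by a parity symbol, indexed by $\gf(2^m)$, is invariant under $G$ \cite[Ch.~8]{MS}.

\subsection{Posterior means}

Let $\C$ be a doubly transitive linear code of length $N$, with a distinguished coordinate $0$. Let $X$ be uniform on $\C$, and let $Z$ have independent entries of mean $\theta\in(0,1)$. Let $P$ contain each coordinate independently with probability $s$. The receiver sees $Y=(XZ,P,X_P)$. Unless $s$ is mentioned, $s=0$. Put
$$F_j=X_j\E[X_j\mid Y],\qquad v_j=1-F_j^2 .$$
By linearity, $F_j$ is a function of $(Z,P)$ alone. The mean square error is
$$\mu(\theta,s)=\E(1-F_j)^2=\E(1-F_j)=\E v_j ,$$
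and we write $\mu(\theta)=\mu(\theta,0)$. It is nonincreasing in both variables, and it is an upper bound on the bit error probability.

For $s=0$ we also use the extrinsic versions
$$f_j=X_j\E[X_j\mid Y_i,\ i\ne j],\qquad \mu^*(\theta)=1-\E f_j^2\ge\mu(\theta).$$
Again $f_j$ is a function of $Z$, and $f_j=(F_j-\theta Z_j)/(1-\theta Z_jF_j)$. Conditioning on the observations gives, for every bounded odd function $\varphi$,
\begin{equation}\label{eq-nish}
\E\varphi(f_j)=\E[f_j\varphi(f_j)] .
\end{equation}
The capacity of $\BSC_\theta$ is $J(\theta)=\sum_{k\ge1}\theta^{2k}/(2k(2k-1))$ nats. A sign of mean $a$ sent through $\BSC_\theta$ conveys information $J(\theta)-J(a\theta)$.

\subsection{Fourier expansions}

Let $z$ have independent entries of mean $\theta$. Put $\sigma=\sqrt{1-\theta^2}$, $\xi_i=(z_i-\theta)/\sigma$ and $\xi_S=\prod_{i\in S}\xi_i$. Every function has an orthonormal expansion $g=\sum_S\hat g(S)\xi_S$. We write $g^{=d}$ and $g^{\le d}$ for its parts of degree $d$ and of degree at most $d$. Let $\partial_ig=\frac12(g|_{z_i=1}-g|_{z_i=-1})$. Then $\hat g(S\cup\{i\})=\sigma\,\widehat{\partial_ig}(S)$ for $i\notin S$.

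For $\theta$ in a compact subinterval of $(0,1)$, hypercontractivity \cite[Ch.~10]{OD} gives a constant $\gamma>0$ with
\begin{equation}\label{eq-hyp}
\|g^{\le d}\|_4^2\le e^{\gamma d}\|g^{\le d}\|_2^2,\qquad \|g^{\le d}\|_2^2\le e^{\gamma d}\|g\|_{4/3}^2 .
\end{equation}
Suppose that $\theta<\theta'$, and that $z'$ and $u$ have independent entries of means $\theta'$ and $\theta/\theta'$. Then $z'u$ is distributed as $z$, and
\begin{equation}\label{eq-smooth}
\E_u\,g(z'u)=\sum_S\rho^{|S|}\hat g(S)\,\xi_S(z'),\qquad \rho=\frac{\theta\sqrt{1-\theta'^2}}{\theta'\sqrt{1-\theta^2}}\le\frac{\theta}{\theta'} ,
\end{equation}
where $\xi_S(z')$ is standardized for the mean $\theta'$.

\section{Concentration of the posterior means}

We first show that a small amount of side information changes few posterior means. Throughout this section, $0<\eta<1-\theta$.

\begin{lemma}\label{lem-side}
For every finite-valued random variable $W$ jointly distributed with $(X,Y)$,
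$$\avg_j\E\big(\E[X_j\mid Y,W]-\E[X_j\mid Y]\big)^2\le\mu(\theta,s)-\mu(\theta+\eta,s)+\eta^2\mu(\theta,s)+\frac{2I(X;W\mid Y)}{\eta^2N}.$$
\end{lemma}
\begin{proof}
Let $Y'$ be a further, independent observation of $X$ through $\BSC_\eta$. The pair $(Y,Y')$ has reliability at most $\theta+\eta$ at each unrevealed coordinate. It is therefore a degraded version of the output with parameters $(\theta+\eta,s)$. The series for $J$ gives
$$\tfrac12\eta^2(1-a^2)\le J(\eta)-J(a\eta)\le\frac{\eta^2(1-a^2)}{2(1-\eta^2)} .$$
Hence
$$I(X;Y'\mid Y)\ge\sum_jI(X_j;Y_j'\mid Y,\ Y_i',\ i\ne j)\ge\tfrac12\eta^2N\mu(\theta+\eta,s).$$
Put $\mu_W=\avg_j\E\Var(X_j\mid Y,W)$. Then also
$$I(X;Y'\mid Y)\le I(X;W\mid Y)+\sum_jI(X_j;Y'_j\mid Y,W)\le I(X;W\mid Y)+\frac{\eta^2N\mu_W}{2(1-\eta^2)} .$$
The left side of the lemma equals $\mu(\theta,s)-\mu_W$, and the claim follows.
\end{proof}

Let $\omega=(\omega_i)$ have independent, identically distributed, finite-valued entries. Suppose that $t$ noise patterns $(Z^{(l)},P^{(l)})$ are read from $\omega$ coordinate by coordinate, by a rule not depending on the coordinate, and that each has parameters $(\theta,s)$. Let $F^{(l)}_j$ and $v^{(l)}_j$ be the corresponding functions, and put
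$$\varepsilon=\mu(\theta,s)-\mu(\theta+\eta,s)+\eta^2+\frac{\ln N}{\eta^2\sqrt N}.$$

\begin{lemma}\label{lem-conc}
Suppose that a real function $\Xi$ satisfies
$$|\Xi(\omega)-\Xi(\omega')|\le\frac LN\sum_{l,j}\Big(|F_j^{(l)}(\omega)-F_j^{(l)}(\omega')|+\one[\omega_j\ne\omega_j']\Big).$$
Then $\E|\Xi-\E\Xi|=O(Lt\sqrt\varepsilon)$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Let $b$ be a median of $\Xi$. Write the law $\nu$ of $\omega$ as $(\nu_1+\nu_2)/2$, where $\Xi\le b$ under $\nu_1$ and $\Xi\ge b$ under $\nu_2$. Marton's inequality \cite{Marton} couples any $\nu'$ with the product measure $\nu$ at expected Hamming distance at most $\sqrt{ND(\nu'\|\nu)/2}$. Since $D(\nu_i\|\nu)\le\ln2$, we can couple $\nu_1$ and $\nu_2$ at expected distance at most $2\sqrt N$.

Put the two coupled samples in random order. This gives $\omega,\omega'$, both of law $\nu$, with
$$\E|\Xi(\omega)-\Xi(\omega')|=2\E|\Xi-b|\ge\E|\Xi-\E\Xi| .$$
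Let $A$ be the set of coordinates where they differ, and take $X$ independent of both.

Fix $l$. Let $W$ consist of $A$, $X_A$, and the two $l$-th noise patterns restricted to $A$. Then $H(W)=O(\sqrt N\ln N)$. Given $W$, the channel outputs formed from $\omega$ and from $\omega'$ determine each other. By Lemma~\ref{lem-side}, both posterior means are close to the same posterior mean given $W$. Thus
$$\avg_j\E\big(F_j^{(l)}(\omega)-F_j^{(l)}(\omega')\big)^2=O(\varepsilon).$$
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

Double transitivity turns this into near independence on \emph{every} small set of coordinates.

\begin{corollary}\label{cor-ind}
For distinct coordinates $i_1,\dots,i_t$, we have $\E\prod_{l}v^{(l)}_{i_l}\le\mu(\theta,s)^t+O(t^2\sqrt\varepsilon)$.
\end{corollary}
\begin{proof}
Let $\Xi$ be the average of $\prod_{l<t}v^{(l)}_{\pi(i_l)}$ over the automorphisms $\pi$ that fix $i_t$. Each $\pi(i_l)$ is uniform on the other $N-1$ coordinates, so Lemma~\ref{lem-conc} applies with $L=4$. The expectation in question equals $\E[v^{(t)}_{i_t}\Xi]=\mu(\theta,s)\E\Xi+O(t\sqrt\varepsilon)$. Now use induction on $t$.
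\end{proof}

\section{From bit errors to block errors for doubly transitive codes}\label{sec-boost}

When $\mu$ is small, the decoder is sensitive mainly to the noise at the few coordinates that remain uncertain. By Corollary~\ref{cor-ind}, a given set rarely consists of such coordinates only. The next proposition converts this into a bound on low-degree Fourier weight.

\begin{proposition}\label{prop-step}
For each compact interval in $(0,1)$ there is $\lambda_0$ with the following property. Let $\theta$ lie in the interval, let $\lambda_0\le\lambda\le\sqrt{\ln N}$, and put $M=e^{-\lambda}$. If $\mu(\theta)\le M$, then $\mu(\theta+2\lambda^{-1/4})\le M^{41/40}$.
\end{proposition}
\begin{proof}
Implied constants, and $\gamma$, depend only on a slightly larger interval. We take $\lambda_0$, and hence $N$, large. Put
\begin{gather*}
\tau=\lambda^{-1/4},\qquad s_0=M^{1/8},\qquad \eta_1=M^{1/32},\qquad\eta_2=N^{-1/6},\\
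d_0=\frac{\lambda}{8\gamma},\qquad d_1=\lambda^{4/3},\qquad k=\lceil\sqrt\lambda\,\rceil,\qquad k'=\frac\lambda{32\gamma}.
\end{gather*}

\emph{Step 1: Choice of parameters.} Choose $(\theta_1,s)$ uniformly in $[\theta,\theta+\tau]\times[0,s_0]$. By monotonicity and Markov's inequality, some choice satisfies
\begin{gather*}
\mu(\theta_1)-\mu(\theta_1+\eta_1)\le\frac{4M\eta_1}{\tau},\qquad -\partial_s\mu(\theta_1,s)\le\frac{4M}{s_0},\\
\mu(\theta_1,s)-\mu(\theta_1+\eta_2,s)\le\frac{4\eta_2}\tau .
\end{gather*}
We work at $\theta_1$. Let $g=1-F_0(z,\emptyset)$ and $g^P=1-F_0(z,P)$. Both take values in $[0,2]$, and $\E g=\|g\|_2^2\le M$.

Apply Lemma~\ref{lem-side} to the channel without revealed symbols, with $W=(P,X_P)$ and $\eta=\eta_1$. Here $I(X;W\mid Y)\le sNH(X_0\mid Y)=O(s_0NM\lambda)$. By transitivity,
\begin{equation}\label{eq-a}
\E_P\|g-g^P\|_2^2=O(\lambda M^{1+1/32}).
\end{equation}

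From now on $v_i$ refers to the channel $(\theta_1,s)$. Let $\kappa_i=\mathrm{Cov}(X_0,X_i\mid Y)$, and read $0/0$ as $0$. Revealing $X_i$ lowers the conditional variance of $X_0$ by $\kappa_i^2/v_i$ on average. Hence $\sum_i\E[\kappa_i^2/v_i]=-(1-s)\partial_s\mu$. Flipping the $i$-th received sign reweights the posterior by a function of $X_i$ that is bounded above and away from zero. Hence $|\partial_ig^P|=O(|\kappa_i|)$, and
\begin{equation}\label{eq-inf}
\sum_i\E\big[(\partial_ig^P)^2/v_i\big]=O(M^{7/8}).
\end{equation}

\emph{Step 2: The uncertain set.} Let $B$ contain each coordinate independently with probability $k'/(4d_1)$. Put
$$V_i=\E[v_i\mid P,B,z_{B^c}],\qquad U=\{i:V_i\ge\sqrt M\},\qquad \pi(S)=\Pr(S\subseteq U\mid P,B).$$
For $|S|=k$, apply Corollary~\ref{cor-ind} with $\eta=\eta_2$ to $k$ noise patterns that share $P$ and $z_{B^c}$ and are independent on $B$. Here $\varepsilon=O(N^{-1/6}\ln N)$, while $M^k\ge\exp(-2(\ln N)^{3/4})$. Thus $\E\prod_{i\in S}V_i\le2M^k$, and
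\begin{equation}\label{eq-pi}
\E\,\pi(S)\le2M^{k/2}.
\end{equation}

\emph{Step 3: Degrees between $d_0$ and $d_1$.} Let $h=\sum\hat g(R)\xi_R$, summed over the sets $R$ with $d_0<|R|\le d_1$ and $k\le|R\cap B|\le k'$. For $d_0<|R|\le d_1$, the mean of $|R\cap B|$ is at most $k'/4$ and is $\Omega(\lambda^{2/3})$. So $R$ is included with probability at least $1/2$, and
\begin{equation}\label{eq-half}
\sum_{d_0<|R|\le d_1}\hat g(R)^2\le2\E_B\|h\|_2^2 .
\end{equation}
Fix $P$ and $B$. Expand $h=\sum_{S\subseteq B}h_S\xi_S$ and $g^P=\sum_{S\subseteq B}g^P_S\xi_S$, where the coefficients are functions of $z_{B^c}$. We have $\|h\|_2^2=\langle g-g^P,h\rangle+\sum_S\E[g_S^Ph_S]$. Split each term of the sum according to whether $S\subseteq U$. This gives
$$\|h\|_2^2\le(\|g-g^P\|_2+b)\|h\|_2+2c,$$
where
$$b^2=\sum_{|S|\le k'}\E\big[(g^P_S)^2\one[S\not\subseteq U]\big],\qquad c^2=\sum_S\E\big[h_S^2\,\one[S\subseteq U]\big].$$
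Consequently,
\begin{equation}\label{eq-abc}
\|h\|_2^2\le2\|g-g^P\|_2^2+2b^2+4c .
\end{equation}

To bound $b$, fix $z_{B^c}$ and take norms over $z_B$. For $i\in B\setminus U$, inequality \eqref{eq-hyp} and H\"older's inequality give
$$\sum_{S\ni i,\ |S|\le k'}(g_S^P)^2\le e^{\gamma k'}\|\partial_ig^P\|_{4/3}^2\le e^{\gamma k'}\,\E_{z_B}\big[(\partial_ig^P)^2/v_i\big]\,(\E_{z_B}v_i^2)^{1/2}.$$
The last factor is at most $V_i^{1/2}\le M^{1/4}$. Summing over $i$ and using \eqref{eq-inf}, we get $\E b^2=O(M^{1+3/32})$.

Each $h_S$ has degree at most $d_1$. So the Cauchy--Schwarz inequality and \eqref{eq-hyp} give
$$c^2\le e^{\gamma d_1}\sum_{|R|\le d_1}\hat g(R)^2\,\one[|R\cap B|\ge k]\,\pi(R\cap B)^{1/2}.$$
The coefficients $\hat g(R)$ do not depend on $P$ or $B$. Bound the factor following $\hat g(R)^2$ by the sum of $\pi(S)^{1/2}$ over the $k$-subsets $S$ of $R$. By \eqref{eq-pi},
$$\E c^2\le2(2e^\gamma)^{d_1}M^{k/4}\le M^4,$$
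since $\lambda k\ge\lambda^{3/2}$ and $d_1=\lambda^{4/3}$. By \eqref{eq-a} and \eqref{eq-abc}, the sum in \eqref{eq-half} is $O(\lambda M^{1+1/32})$.

\emph{Step 4: A decoder for the better channel.} The lowest degrees satisfy
$$\|g^{\le d_0}\|_2^2\le e^{\gamma d_0}\|g\|_{4/3}^2=O(M^{11/8}).$$
On $\BSC_{\theta_1+\tau}$, estimate $X_0$ as follows. Add noise to obtain $\BSC_{\theta_1}$, take the posterior mean, and average over the added noise. By \eqref{eq-smooth}, the mean square error is at most
$$\sum_R(1-\tau)^{2|R|}\hat g(R)^2\le O(\lambda M^{1+1/32})+e^{-2\tau d_1}\le M^{41/40}.$$
Since $\theta_1+\tau\le\theta+2\tau$, the proposition follows.
\end{proof}

The required improvements of the channel are summable, so the proposition can be iterated.

\begin{theorem}\label{thm-boost}
For $0<\theta<\theta'<1$ there is $\mu_0>0$ such that every doubly transitive binary linear code of length $N$ with $\mu(\theta)\le\mu_0$ satisfies
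$$\mu(\theta')\le\exp(-\sqrt{\ln N}).$$
\end{theorem}
\begin{proof}
Put $\lambda_j=(41/40)^j\lambda_0$. Enlarge $\lambda_0$ so that $\sum_j2\lambda_j^{-1/4}\le\theta'-\theta$, and let $\mu_0=e^{-\lambda_0}$. Apply Proposition~\ref{prop-step} on $[\theta,\theta']$ with $\lambda=\lambda_0,\lambda_1,\dots$ until $\lambda_j>\sqrt{\ln N}$.
\end{proof}

\begin{corollary}\label{cor-block}
Consider doubly transitive linear codes whose minimum distances satisfy $d\exp(\sqrt{\ln N})/N\to\infty$. If their bit error probability on $\BSC_\theta$ tends to zero, then so does their block error probability on $\BSC_{\theta'}$, for every $\theta'\in(\theta,1)$.
\end{corollary}
\begin{proof}
The bit error probability is $\E(1-|F_j|)/2\ge\mu/4$, so $\mu(\theta)\to0$. By Theorem~\ref{thm-boost}, bitwise decoding on $\BSC_{\theta'}$ makes $o(d)$ errors in expectation. The nearest codeword to its output is therefore correct with probability tending to one.
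\end{proof}

\section{Arrays invariant under the affine group}\label{sec-array}

It remains to supply the starting point for Theorem~\ref{thm-boost}. In this section and the next, $\Omega=\gf(2^m)$, $N=2^m$, and $m$ runs through a sequence whose least prime factors tend to infinity. All limits are taken along a fixed nonprincipal ultrafilter, so every bounded sequence converges.

Let $R$ be a complex array on $\Omega^I$, where $I$ is a fixed finite set of labels, and let $|R|$ be its $\ell^2$ norm. For $B\subseteq I$, view $R$ as a matrix $R_B$ with rows indexed by $\Omega^B$, and put $\Gamma_B(R)=R_BR_B^*$. This matrix is positive semidefinite, has trace $|R|^2$, and has the same operator norm as $\Gamma_{I\setminus B}(R)$. A bounded sequence of arrays is \emph{primitive} if $\|\Gamma_B(R)\|\to0$ for all $\emptyset\ne B\subsetneq I$. Equivalently, $\tr\Gamma_B(R)^2\to0$ for these $B$. Sums and norm limits of primitive sequences are primitive. A primitive sequence is asymptotically orthogonal to every bounded tensor product of two arrays on complementary nonempty label sets.

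Let $T$ be an array on $\Omega^I$ that is invariant under the affine maps. Let $T_{a=j}$ be the slice on which the entry with label $a$ equals $j$. All slices have the same norm, denoted by $\|T\|$, and $\|T\|^2=|T|^2/N$. We say that $T$ is \emph{primitive at $a$} if $T_{a=0}$ is primitive. A sequence of such arrays with $|I|\ge2$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item $\|T\|$ is bounded, and $T$ vanishes on tuples with a repeated entry.
\item Squaring all entries of the tuple multiplies $T$ by a scalar $\chi$, which may depend on $m$.
\item $N^{-1/2}T$ is primitive.
\end{enumerate}
For any fixed label $a$, condition 3) is equivalent to
\begin{equation}\label{eq-diff}
\avg_{j,j'}\ \tr\big(\Gamma_B(T_{a=j})\Gamma_B(T_{a=j'})\big)\to0\qquad\text{for all }\emptyset\ne B\subseteq I\setminus\{a\}.
\end{equation}

Identify two sequences if the norm of their difference tends to zero. Let $\K_I$ be the closed span of the admissible sequences in the resulting Hilbert space, the ultraproduct. It is the orthogonal sum, over $\chi$, of the closed spaces of admissible sequences with given $\chi$. If $|I|=2$, then $T$ is constant off the diagonal, and 3) forces $\|T\|\to0$. Thus $\K_I=0$ in this case.

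Let $U$ and $U'$ be admissible on label sets with $I\cap I'=\{a\}$. Their \emph{gluing} is
$$(U\star U')(x)=U(x_I)U'(x_{I'}),$$
set to zero on tuples with a repeated entry. By double transitivity these tuples carry $O(1/N)$ of the squared norm, so we may ignore them.

\begin{lemma}\label{lem-glue}
The gluing $U\star U'$ is admissible. If $U$ is primitive at a label $b\ne a$, then so is $U\star U'$.
\end{lemma}
\begin{proof}
The slice of $U\star U'$ at $a=j$ is $U_{a=j}\otimes U'_{a=j}$. Traces multiply over tensor products, so \eqref{eq-diff} is inherited.

Let $R$ be the slice at $b=0$, and let $B$ be a nonempty proper subset of its labels. Passing to the complement, assume that $a\notin B$. If $B\subseteq I$, then $\Gamma_B(R)=\|U'\|^2\Gamma_B(U_{b=0})$, whose norm tends to zero. Otherwise $B'=B\cap I'$ is nonempty, and
$$\Gamma_B(R)=\sum_{j\ne0}\Gamma_{B\cap I}(U_{b=0,a=j})\otimes\Gamma_{B'}(U'_{a=j}).$$
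Each first factor has trace $\|U\|^2/(N-1)$. Hence
$$\tr\Gamma_B(R)^2\le\frac{\|U\|^4}{(N-1)^2}\sum_{j,j'}\tr\big(\Gamma_{B'}(U'_{a=j})\Gamma_{B'}(U'_{a=j'})\big)\to0 .\qedhere$$
\end{proof}

The next lemma is where the cyclotomic cosets enter.

\begin{lemma}\label{lem-cut}
An admissible sequence that is orthogonal to all gluings is primitive at every label.
\end{lemma}
\begin{proof}
Suppose that $T$ is not primitive at $a$, and put $R=T_{a=0}$. For some partition $I\setminus\{a\}=B\cup B'$ into nonempty sets, the largest eigenvalue $\beta$ of $\Gamma_B(R)$ is bounded away from zero. Its eigenspace has dimension at most $\|T\|^2/\beta$, and it is invariant under $G_0$. By Lemma~\ref{lem-coset}, multiplications act trivially on it. Choose a unit vector $u$ in it that is an eigenvector of squaring, and let $u'=u^*R_B$, an array on $\Omega^{B'}$.

Extend these by translation, putting $U(x)=u(x_B-x_a)$ and $U'(x)=u'(x_{B'}-x_a)$. Both satisfy 1) and 2), because $u$ lies in the column space of $R_B$ and $u'$ lies in its row space. Moreover,
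$$\Gamma_B(u)\preceq\beta^{-1}\Gamma_B(R),\qquad \Gamma_{B'}(u')\preceq\Gamma_{B'}(R).$$
Partial traces preserve this order, so $U$ and $U'$ inherit \eqref{eq-diff} from $T$. Finally, $\langle T,U\star U'\rangle=|u'|^2=\beta$ does not tend to zero, a contradiction.
\end{proof}

\begin{proposition}\label{prop-leaf}
Let $T$ be admissible on $I$. For some $a\in I$ there is a primitive sequence $V$ with $\lim|V|\le1$ and
$$\lim|\langle T_{a=0},V\rangle|^2\ge\tfrac12\lim\|T\|^2 .$$
\end{proposition}
\begin{proof}
We may assume that $\lim\|T\|>0$. Call a nonzero admissible sequence a \emph{block} if it is orthogonal to all gluings. A block has at least three labels, and by Lemma~\ref{lem-cut} it is primitive at each of them. The span of the gluings splits according to $\chi$, so blocks and gluings together span $\K_I$.

By induction on $|I|$, the space $\K_I$ is the closed span of \emph{trees}. A tree is built from one block by repeatedly gluing on another block at a single label. It can be built starting from any of its blocks.

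Call a label a \emph{leaf} if it belongs to only one block. By Lemma~\ref{lem-glue}, a tree is primitive at each leaf. At any other label, its slice is a tensor product. Hence trees with different sets of leaves are orthogonal. A tree with $e$ blocks has at least $2e+1$ labels, of which at most $e-1$ are not leaves. So more than half of its labels are leaves.

We can therefore write $T=\sum_\Lambda T_\Lambda$ orthogonally, where $|\Lambda|>|I|/2$ and $T_\Lambda$ is primitive at every label in $\Lambda$. Put $T^a=\sum_{\Lambda\ni a}T_\Lambda$. It is primitive at $a$, and $\langle T,T^a\rangle=\|T^a\|^2$. Also $\sum_a\|T^a\|^2\ge\frac12|I|\,\|T\|^2$. Choose $a$ with $\|T^a\|^2\ge\frac12\|T\|^2$, and let $V$ be the normalized slice $T^a_{a=0}$.
\end{proof}

\section{Bit errors of affine-invariant codes}

In this section $\C$ is a $G$-invariant linear code of length $2^m$, and $s=0$. The limits of $\mu$ and $\mu^*$ are monotone functions of $\theta$. We fix a point $\theta\in(0,0.95)$ at which both are continuous, and we write $f=f_0$. Define
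$$\psi(x)=\artanh(\theta x),\qquad e(x)=-\frac{\ln(1-\theta^2x^2)}{2\theta},\qquad \ell=\psi-e .$$
We will see that symmetry puts half of the variance of $\psi(f)$ on primitive polynomials, whereas optimality of the decoder allows less.

For small $\eta>0$, let $u$ have independent entries of mean $1-\eta$, and put $z^-=zu$. Let $f^-$ be the function $f_0$ for the parameter $\theta(1-\eta)$. By orthogonality of conditional expectations,
\begin{equation}\label{eq-Delta}
\Delta(\eta):=\lim\E\big(f^-(z^-)-f(z)\big)^2=\lim\big(\mu^*(\theta(1-\eta))-\mu^*(\theta)\big),
\end{equation}
and this tends to zero with $\eta$. Compare $\psi(f)$ with $\E_u\psi(f^-(zu))$, whose coefficients decay geometrically by \eqref{eq-smooth}. It follows that no variance escapes to unbounded degree:
\begin{equation}\label{eq-stable}
\lim\Var\psi(f)=\sum_{k\ge1}\lim\|\psi(f)^{=k}\|_2^2 .
\end{equation}

The key to the symmetry is that all the functions $\psi(f_j)$ are derivatives of one $G$-invariant function. Let
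$$\Phi(z)=\ln\sum_{w\in\C}\prod_i(1+\theta z_iw_i).$$
Then $\Phi-\ln(1+\theta z_jf_j)$ does not depend on $z_j$, so $\partial_j\Phi=\psi(f_j)$.

\begin{lemma}\label{lem-adm}
Fix $k\ge1$. Let $T(x_0,\dots,x_k)=\hat\Phi(\{x_0,\dots,x_k\})$ for distinct entries, and let $T=0$ otherwise. Then $T$ is admissible.
\end{lemma}
\begin{proof}
Write $\psi_j=\psi(f_j)$. The slices of $T$ list the numbers $\sigma\hat\psi_j(S)$ with $|S|=k$. So 1) and 2) hold.

Let $A$ be a uniformly random subset of $\Omega$. Let $z,z'$ be noise vectors that agree on $A$ and are independent elsewhere, and put $\Xi=\avg_j\psi_j(z)\psi_j(z')$. Given $z_j$, the value $\psi_j$ is a bounded Lipschitz function of $F_j$. Apply Lemma~\ref{lem-conc} with $\eta$ fixed, and then let $\eta\to0$. This gives $\Var\Xi\to0$.

Fix $1\le b\le k$. For $b$-sets $S,S'$, put
$$Q(S,S')=\avg_j\sum_{R\cap(S\cup S')=\emptyset}2^{-|R|}\,\hat\psi_j(S\cup R)\,\hat\psi_j(S'\cup R).$$
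The functions $\one[A\cap(S\cup S')=\emptyset]\,\xi_S(z)\xi_{S'}(z')$ are centered and pairwise orthogonal. Each has squared norm $2^{-|S\cup S'|}$, and inner product $2^{-|S\cup S'|}Q(S,S')$ with $\Xi$. By Bessel's inequality, $\sum Q(S,S')^2\le4^b\Var\Xi\to0$.

For each $j$ and $R$, the summand defining $Q$ is a positive semidefinite matrix. So the part of $Q$ with $|R|=k-b$ also tends to zero in operator norm. Up to a constant factor and the ordering of tuples, this part is $N^{-1}\Gamma_B(T)$ with $|B|=b$. This proves 3).
\end{proof}

A homogeneous polynomial in the $\xi_i$ of degree $k\ge2$ is called \emph{primitive} if its symmetric array of coefficients is primitive. We need the following central limit theorem. Take independent copies, indexed by $i$, of a fixed finite family of centered orthonormal variables on a finite probability space. Consider homogeneous polynomials in them that use each index at most once per monomial. If their coefficient arrays are primitive, then they are asymptotically normal. Indeed, their influences tend to zero, so the invariance principle \cite{MOO} replaces the variables by Gaussians. The contractions of the arrays also tend to zero, which gives normality by \cite{NP}.

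\begin{lemma}\label{lem-opt}
If $V$ is a primitive polynomial of degree $k\ge2$ and norm $1$, then $\lim\E[\ell(f)V]=0$.
\end{lemma}
\begin{proof}
Suppose that $X_0$ has conditional mean $a$, and that we report $x\in[-1,1]$. The conditional mean of $\ell(X_0x)$ is $a\psi(x)-e(x)$. Its derivative in $x$ is $(a-x)\psi'(x)$, so it is largest at $x=a$. Thus the posterior mean maximizes the expected value of $\ell$. One competitor multiplies the received word by a fixed sign vector $u$ and applies the decoder for $\theta(1-\eta)$. Hence, for every $u$,
\begin{equation}\label{eq-opt}
\E_z\,\ell(f^-(zu))\le\E\,\ell(f).
\end{equation}

Write $V(u)$ and $V(z^-)$ for the polynomial with the same coefficients in the standardized entries of $u$ and $z^-$. Let $u'$ be a conditionally independent copy of $u$ given $z^-$. The correlation of $u_i$ and $z_i^-$ is a constant $r>0$, and that of $u_i$ and $u_i'$ is $r^2$.

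The coefficient array of any linear combination of $V(z^-),V(u),V(u')$ is the array of $V$ tensored with a fixed array, so it is primitive. Hence the triple converges in law to
$$\big(G_1,\ \alpha G_1+\alpha'G_2,\ \alpha G_1+\alpha'G_3\big),\qquad\alpha=r^k,\quad\alpha'=\sqrt{1-\alpha^2},$$
where $G_1,G_2,G_3$ are independent standard Gaussians.

Let $D\ge0$ be bounded and continuous with $\E D(G_1)=1$, and put $D^*(x)=\E D(\alpha x+\alpha'G_2)$. Expanding the square and using the joint limit shows that
$$\E\Big(\E[D(V(u))\mid z^-]-D^*(V(z^-))\Big)^2\to0 .$$
Multiply \eqref{eq-opt} by $D(V(u))$ and average over $u$. With \eqref{eq-Delta}, this gives
$$\lim\E\big[\ell(f^-(z^-))\,\big(D^*(V(z^-))-1\big)\big]\le O(\sqrt{\Delta(\eta)}),$$
where the implied constant depends only on $\theta$.

Let $D$ approach $\exp(tx/\alpha-t^2/(2\alpha^2))$ in Gaussian $L^2$. Then $D^*$ approaches $e^{tx-t^2/2}=1+tx+O(t^2)$. Taking both signs of $t$, and using \eqref{eq-Delta} again, we get
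$$\big|\lim\E[\ell(f(z))V(z^-)]\big|=O\big(|t|+\sqrt{\Delta(\eta)}/|t|\big)\qquad(0<|t|\le1).$$
By \eqref{eq-smooth}, $\E[V(z^-)\mid z]=\rho^kV(z)$, and $\rho\to1$ as $\eta\to0$. Let $\eta\to0$ and then $t\to0$.
\end{proof}

The bound $0.95$, and with it the restriction on the rate, comes from the following inequality. Put
$$a(x)=\artanh x,\qquad p(x)=-\tfrac12\ln(1-x^2),\qquad q(x)=x\,a(x).$$

\begin{lemma}\label{lem-scalar}
For $0\le x<y\le0.95$,
$$2(p(y)-p(x))^2<(q(y)-q(x))^2+(y^2-x^2)a(x)^2 .$$
\end{lemma}
\begin{proof}
Let $h_\pm=\sqrt2\,p\pm q$ and $\varsigma(x,y)=(h_-(y)-h_-(x))/(y^2-x^2)$. The claim is that
$$\varsigma(x,y)\,(h_+(y)-h_+(x))<a(x)^2 .$$
We have $h_-(x)=\sum_{k\ge1}\big(\frac{\sqrt2}{2k}-\frac1{2k-1}\big)x^{2k}$, and the coefficients with $k\ge2$ are positive. So $h_-$ is convex as a function of $x^2$, and $\varsigma$ increases in both variables.

Since $h_-(0.55)>-0.086$ and $h_-(0.95)<-0.094$, we have $\varsigma<0$ for $x\le0.55$, and the claim holds there. For $x\in[x_1,x_2]$, it suffices that
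$$\varsigma(x_2,0.95)\,(h_+(0.95)-h_+(x_1))<a(x_1)^2,$$
where $\varsigma(0.95,0.95)$ is understood as a limit. Table~\ref{tab} verifies this.
\end{proof}

\begin{table}[h]
\centering
\caption{Numerical bounds for Lemma~\ref{lem-scalar}}\label{tab}
\begin{tabular}{|c|c|c|c|}\hline
$[x_1,x_2]$ & $\varsigma(x_2,0.95)\le$ & $h_+(0.95)-h_+(x_1)\le$ & $a(x_1)^2\ge$\\ \hline
$[0.55,0.7]$ & $0.09$ & $2.80$ & $0.38$\\
$[0.7,0.8]$ & $0.24$ & $2.31$ & $0.75$\\
$[0.8,0.9]$ & $0.62$ & $1.79$ & $1.20$\\
$[0.9,0.95]$ & $1.17$ & $0.89$ & $2.16$\\ \hline
\end{tabular}
\end{table}

\begin{proposition}\label{prop-bit}
Let $\theta_0\le0.95$. Consider $G$-invariant linear codes of length $2^m$, where the least prime factor of $m$ tends to infinity. If the upper limit of their rates is less than $J(\theta_0)/\ln2$, then $\mu(\theta_0)\to0$.
\end{proposition}
\begin{proof}
It suffices to prove this along every nonprincipal ultrafilter. Choose the continuity point $\theta<\theta_0$ so that $J(\theta)/\ln2$ still exceeds the limiting rate.

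Consider a degree $k$ with $\lim\|\psi(f)^{=k}\|_2>0$. The array $T$ of Lemma~\ref{lem-adm} is then a nonzero element of $\K_I$ with $|I|=k+1$, so $k\ge2$. Apply Proposition~\ref{prop-leaf} to it. Since $T$ is real and symmetric, we may adjust the phase of $V$, take its real part, symmetrize it and normalize it. This gives a primitive polynomial $V_k$ of degree $k$ and norm $1$ with
$$\lim\langle\psi(f),V_k\rangle^2\ge\tfrac12\lim\|\psi(f)^{=k}\|_2^2 .$$
By Lemma~\ref{lem-opt}, we may replace $\psi(f)$ by $e(f)$ on the left. The $V_k$ are centered and orthonormal. So Bessel's inequality and \eqref{eq-stable} give
\begin{equation}\label{eq-var}
\lim\Var\psi(f)\le2\lim\Var e(f).
\end{equation}

Let $x$ and $y$ be independent, each with the limiting law of $\theta|f|$. By \eqref{eq-nish},
$$\theta^2\lim\Var\psi(f)=\Var q(x)+\E[(\theta^2-x^2)a(x)^2],\qquad\theta^2\lim\Var e(f)=\Var p(x).$$
Thus \eqref{eq-var} says that
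$$\E\big[(q(x)-q(y))^2-2(p(x)-p(y))^2+(\theta^2-x^2)a(x)^2+(\theta^2-y^2)a(y)^2\big]\le0 .$$
By Lemma~\ref{lem-scalar}, the integrand is positive unless $x=y\in\{0,\theta\}$. Hence $|f|$ tends in probability to $0$ or to $1$.

In the first case,
$$H(Y)\ge\sum_jH(Y_j\mid Y_i,\ i\ne j)=N(\ln2-o(1)).$$
Then $\ln|\C|\ge I(X;Y)\ge N(J(\theta)-o(1))$, contrary to the choice of $\theta$. So $|f|\to1$, and $\mu(\theta_0)\le\mu^*(\theta)\to0$.
\end{proof}

\section{Block errors of BCH codes}

We use one more published result, the threshold theorem of Tillich and Z\'emor \cite{TZ}. For $0<\theta<\theta'<1$ there is $c>0$ with the following property. If a binary linear code of minimum distance $d$ has block error probability at most $1/2$ on $\BSC_\theta$, then it has block error probability at most $e^{-cd}$ on $\BSC_{\theta'}$. The transfer from the BSC to other channels below follows \cite{Sas} and \cite{PR}.

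\begin{theorem}\label{thm-main}
Let $m$ run through a sequence whose least prime factors tend to infinity, for instance the primes, and let $n=2^m-1$. Suppose that the rates of the codes $\C_{(2,n,\delta_m,1)}$ tend to $R\le0.83$. Let $W$ be a BMS channel of capacity greater than $R$ bits. Then the block error probability of these codes on $W$ is at most
$$\exp(-cn/\log n)$$
for all large $m$, where $c>0$ depends only on $R$ and $W$. The same holds for the extended codes.
\end{theorem}
\begin{proof}
We have $J(0.95)/\ln2=0.8313\ldots$. Choose $0<\theta_0<\theta_1<\theta_2<0.95$ such that $\BSC_{\theta_0}$ has capacity greater than $R$ and $\BSC_{\theta_2}$ has capacity less than that of $W$.

By Proposition~\ref{prop-bit}, the extended codes have $\mu(\theta_0)\to0$. By \eqref{eq-bch} and Corollary~\ref{cor-block}, their block error probability on $\BSC_{\theta_1}$ tends to zero. For the cyclic codes, the receiver supplies a random sign in place of the missing symbol. This multiplies the error probability by at most $1/(1-\theta_1)$.

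By \cite{TZ} and \eqref{eq-bch}, the block error probability on $\BSC_{\theta_2}$ is $\exp(-\Omega(n/\log n))$ for both families. By Fano's inequality, $H(X\mid Y)$ on this channel obeys a bound of the same form.

Write $W=\BSC_\Theta$, and define $\theta_W\ge\theta_2$ by $J(\theta_W)=\E J(\Theta)$. Mrs.\ Gerber's lemma \cite{WZ} states that $J(a\theta)$ is a concave function of $J(\theta)$ for each $a\in[-1,1]$. Hence
$$\E[J(\Theta)-J(a\Theta)]\ge J(\theta_W)-J(a\theta_W)\ge J(\theta_2)-J(a\theta_2).$$
So $W$ conveys at least as much information as $\BSC_{\theta_2}$, whatever the input distribution. Replace the channel one coordinate at a time, conditioning on the other outputs. No replacement increases $H(X\mid Y)$. Finally, the block error probability is at most $H(X\mid Y)$.
\end{proof}

Increasing $\delta$ by one removes at most $m$ dimensions, so every limiting rate occurs. The digit description of cosets gives explicit choices.

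\begin{example}
Let $\delta=2^{m-r}$. A nonzero exponent lies in the defining set exactly when its binary expansion has a circular run of $r$ zeros; see \cite{Mann} and \cite[Sec.~VII-B]{LLDL}. Let $m$ run through primes with $m/2^r\to2\ln2$. The number of maximal runs of length at least $r$ is asymptotically Poisson with mean $\ln2$ \cite{AGG}, so the rate tends to $1/2$. By Theorem~\ref{thm-main}, these codes have vanishing block error probability for every crossover probability below the Shannon limit $0.110\ldots$. At this rate, the bound of \cite{HSS} reaches $0.0449\ldots$.
\end{example}

\section{Concluding remarks}

This paper has established the following.
\begin{enumerate}
\item Binary primitive BCH codes with $m$ prime and rate at most $0.83$ achieve capacity for block errors on every BMS channel. The error probability is $\exp(-\Omega(n/\log n))$.
\item For every doubly transitive linear code on the BSC, a sufficiently small bit error probability becomes at most $\exp(-\sqrt{\ln N})$ after a small improvement of the channel.
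\item The bit and block thresholds on the BSC coincide for all doubly transitive linear codes with $d\exp(\sqrt{\ln N})/N\to\infty$. This includes extended primitive binary BCH codes of every rate below $1$, for all $m$.
\end{enumerate}

We have not proved that BCH codes achieve capacity at rates above $0.83$, or when $m$ has a bounded prime factor. The first restriction comes only from Lemma~\ref{lem-scalar}, and the second only from Lemma~\ref{lem-coset}. By item 3), a proof of vanishing bit error probability on the BSC in these cases would extend Theorem~\ref{thm-main} to them.

\end{document}
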